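\documentclass{amsart}
\usepackage{amsmath,amssymb,anysize,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\KhR}{\mathrm{KhR}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
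\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Tw}{\mathsf{T}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\title{Skein lasagna modules of the projective planes and affine $\fsl_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The skein lasagna module of Morrison, Walker and Wedrich extends $\gl_N$ link homology to smooth 4-manifolds. For $\CPb$ it was known only in a few gradings, even in the case $N=2$ of Khovanov homology.

We determine this module in all gradings and for all $N$, in characteristic zero. It is the cohomology of an abelian subalgebra of the affine Lie algebra $\widehat{\fsl}_N$, with coefficients in the level one integrable representations. In particular, for each class in $H_2(\CPb)$ it is infinite-dimensional, but finite-dimensional in each homological degree.

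We also prove that for all $N\ge 2$ the module vanishes for $\CP$, and for every 4-manifold containing a sphere of positive self-intersection.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Skein lasagna modules}

Morrison, Walker and Wedrich \cite{MWW} extended the $\gl_N$ Khovanov--Rozansky homology $\KhR_N$ to an invariant $S_N(X,L)$ of a compact oriented smooth 4-manifold $X$ and a framed link $L\subset\partial X$. It has a homological grading $h$ and a quantum grading $q$. For empty $L$ it splits into summands $S_N(X;\alpha)$ indexed by $\alpha\in H_2(X)$. Throughout the paper $N\ge 2$ and the coefficients are $\C$. By extension of scalars, the results hold over any field of characteristic zero.

Manolescu and Neithalath \cite{MN} expressed the module of a 2-handlebody through the homologies of all cables of the attaching link, and computed it for $S^2\times D^2$. The next cases are the $(\pm1)$-framed unknots. They give $\CP$ and $\CPb$, and their cables are the torus links $T(n,\pm n)$ with all possible orientations. For $N=2$, Ren and Willis \cite{RW} proved that $S_2(\CP)=0$ and computed $S_2(\CPb)$ in extremal homological degrees. Conjectures for the other degrees appear in \cite[Section 6.9]{RW} and \cite[Conjecture 4.3]{RvM}.

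Alishahi, Gorsky and Liu \cite{AGL} point to the computation of $S_2(\CPb)$ as an open problem. Extending work of McCulloch \cite{McC}, they solve its analogue for the Floer lasagna module of Chen \cite{Chen}. In this paper we solve the original problem, for every $N$.

\subsection{The case of $\CPb$}

Let $U=\C[x,y]/(x^N)$, and regard $\fa=yU$ as an abelian Lie algebra. It acts on $U$ by multiplication, and hence on $A_n=\wedge^nU$ by the Leibniz rule. Define $\kappa_0:A_{n+N}\to A_n$ by
\begin{equation}
\label{eq: kappa0}
\kappa_0\left(yu_1\wedge\cdots\wedge yu_n\wedge 1\wedge x\wedge\cdots\wedge x^{N-1}\right)=u_1\wedge\cdots\wedge u_n,
\end{equation}
and by zero on the wedges of monomials which miss one of $1,x,\ldots,x^{N-1}$. This map commutes with $\fa$. For $\alpha\ge 0$ let
$$
\cF_\alpha=\varprojlim\left(A_\alpha\leftarrow A_{\alpha+N}\leftarrow A_{\alpha+2N}\leftarrow\cdots\right).
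$$
The limit is taken in vector spaces graded by a \emph{weight} $(i,j)$. On $A_\alpha$ the weight is the degree in $(x,y)$, and on the other terms this degree is shifted so that $\kappa_0$ preserves it. Thus $\cF_\alpha$ is the charge $\alpha$ part of the Fock space of $N$ free fermions. The Lie algebra homology $H_*(\fa;\cF_\alpha)$ is computed by the Koszul complex $\cF_\alpha\otimes\wedge\fa$, which is finite-dimensional for each $j$.

\begin{theorem}
\label{thm: negative intro}
For all $N\ge 2$ and $\alpha\ge 0$, the module $S_N(\CPb;\pm\alpha)$ is isomorphic to the graded dual of $H_*(\fa;\cF_\alpha)$. The dual of a class of weight $(i,j)$ in $H_k$ has gradings
\begin{equation}
\label{eq: gradings}
h=\alpha(\alpha-1)-2j+k,\qquad q=\alpha(N-\alpha)-2i+2j.
\end{equation}
Equivalently, let $\fz\subset\fsl_N$ be the centralizer of a principal nilpotent, and let $L(\Lambda_\alpha)$ be the level one integrable $\widehat{\fsl}_N$-module indexed by $\alpha\bmod N$. Then, with cohomology taken in the graded sense,
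$$
S_N(\CPb;\pm\alpha)\simeq H^*\left(t\,\fz[t];L(\Lambda_\alpha)\right).
$$
\end{theorem}

\begin{corollary}
\label{cor: size}
Let $0\le r<N$ be the residue of $\alpha$.
\begin{enumerate}
\item[(a)] The space $S_N(\CPb;\alpha)$ is finite-dimensional in each homological degree. Its top homological degree is $\alpha^2-\frac{1}{N}\left(\alpha^2+r(N-r)\right)$, where it has dimension $\binom{N}{r}$.
\item[(b)] Its total dimension is infinite. More precisely,
$$
\sum_{i,j,k}(-1)^ku^iv^j\dim H_k(\fa;\cF_\alpha)_{i,j}
=\sum_{\substack{(m_0,\ldots,m_{N-1})\in\Z^N\\ \sum m_a=\alpha}}u^{\sum am_a}\,v^{\sum\binom{m_a}{2}}\ \prod_{a=1}^{N-1}\prod_{b\ge1}\frac{1-u^av^b}{1-v^b}.
$$
\end{enumerate}
\end{corollary}

\begin{example}
For $\alpha=0$ the module $L(\Lambda_0)$ begins with $\C\oplus\fsl_N$. The Koszul differentials $\fz\to\fsl_N$ and $\wedge^2\fz\to\fsl_N\otimes\fz$ are injective. Hence $S_N(\CPb;0)$ has dimensions $1,0,N^2-N$ in homological degrees $0,-1,-2$. For $N=2$ the classes with $h\ge-3$ have bidegrees $(0,0)$, $(-2,2)$, $(-2,4)$, $(-3,0)$ and $(-3,2)$.
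\end{example}

By the connected sum formula of \cite{MN}, Theorem \ref{thm: negative intro} is also a blow-up formula: blowing up any $X$ tensors $S_N(X,L)$ with the space above, summed over all $\alpha\in\Z$. The characters of the same level one modules appear in the blow-up formula of Vafa and Witten \cite{VW}.

\subsection{The case of $\CP$}

With the opposite orientation nothing survives.

\begin{theorem}
\label{thm: positive intro}
For all $N\ge2$ we have $S_N(\CP)=0$.
\end{theorem}

\begin{corollary}
\label{cor: spheres}
Suppose that a connected 4-manifold $X$ contains an embedded sphere $\Sigma$ with $[\Sigma]^2>0$, or more generally an immersed sphere with $p$ positive double points and $[\Sigma]^2>4p$. Then $S_N(X,L)=0$ for all $L$ and all $N\ge2$. In particular, $S_N(S^2\times S^2)=0$.
\end{corollary}

For $N=2$ and embedded spheres this is due to Ren and Willis \cite[Theorem 1.4]{RW}. The vanishing of $S_2(S^2\times S^2)$ was also proved by Sullivan and Zhang \cite{SZ}.

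\subsection{Methods and future directions}

The proof has two parts. The first replaces the cables with mixed orientations by a sequence of symmetric powers of a single strand. For $N=2$ this is the Kirby color of Hogancamp, Rose and Wedrich \cite{HRW}, which uses the symmetric group action of \cite{GLW}. For general $N$ we use traces twisted by the full twist, an idea taken from \cite{GW,GHW}. We do not assume that link homology is functorial for knotted foams.

The second part computes the symmetric part of $\KhR_N(T(n,n))$ near its extremal homological degree as $n\to\infty$. Its inputs are the $y$-ified homology of the full twist, found by Gorsky and Hogancamp \cite{GH}, and Haiman's vanishing theorem \cite{Haiman}. The description of the $\gl_N$ differential by a section of the tautological bundle on the Hilbert scheme was proposed in \cite{GNR}. Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW} observed, for stable torus knots, that Rasmussen's spectral sequence collapses after $y$-ification.

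The remaining difficulty is to set $y_1=\cdots=y_n=0$, which could create new differentials. We show that in a growing range of degrees this specialization can be replaced by taking homology over $\fa$. Over $\fa$, the link splitting map of \cite{GH} identifies the symmetric part of the $y$-ified complex with $A_n$.

Theorem \ref{thm: negative intro} gives the module as the homology of an explicit complex. We do not derive a closed formula for its Poincar\'e series. The last step of the proof also uses that there is only one full twist, which leaves the following.

\begin{problem}
Find the analogue of Theorem \ref{thm: negative intro} for the disk bundles over $S^2$ of Euler number at most $-2$.
\end{problem}

\subsection{Organization of the paper}

Section \ref{sec: background} collects facts about foams and Soergel bimodules. Section \ref{sec: cobordisms} describes the cobordism maps between cables of the 1-framed unknot, and Section \ref{sec: lasagna} rewrites the lasagna modules using symmetric powers. Section \ref{sec: Fock} contains elementary lemmas on the Fock space. The main computation is in Section \ref{sec: Tnn}. The results above are deduced in Sections \ref{sec: negative} and \ref{sec: positive}.

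\section{Background on Khovanov--Rozansky homology}
\label{sec: background}

\subsection{Webs and foams}

We use the $\gl_N$ foams of \cite{QR,RoW,ETW}, with the equivariant parameters set to zero. A \emph{boundary sequence} $\ba$ is a finite sequence of points, each oriented up or down and labeled by one of $1,\ldots,N$. Its \emph{flux} is the signed sum of the labels. We write $\uparrow$ and $\delta$ for the upward points labeled $1$ and $N$, and $\delta^*$ for the downward point labeled $N$.

An \emph{elementary web} consists of vertical strands and one upward merge, upward split, cup or cap. A web $W:\ba\to\bb$ is a word in elementary webs. We write composition as a product, and $\sqcup$ for placing side by side. The space $\Hom(W,W')$ contains the foams of all degrees. The reflected web $W^\vee$ is biadjoint to $W$, and the adjunctions provide foams $\coev:\one_\bb\to WW^\vee$ and $\ev:WW^\vee\to\one_\bb$.

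Let $B_i$ be the web which merges the strands $i,i+1$ of $\uparrow^n$ and splits them again. A dot has $q$-degree $2$, and the unknot has homology $q^{1-N}\C[x]/(x^N)$. The positive crossing $\sigma_i$ is the complex $qB_i\to\one$, with $\one$ in homological degree $0$. A positive kink then shifts gradings by $q^{1-N}$. The symbol $\doteq$ means equality up to a nonzero scalar.

We need the following standard facts from the above references.
\begin{enumerate}
\item[(W1)] Up to a shift, $\Hom(\one_\ba,W)$ is the state space of the closure of $W$, and its dimension is the evaluation of that closed web. A nonzero element has nonzero composition with some foam $W\to\one_\ba$. The linear relations between webs lift to isomorphisms of direct sums.
\item[(W2)] Diagrams of knotted webs define complexes. Their homotopy types are invariant under the second and third Reidemeister moves and under sliding vertices past strands. We normalize the crossings with higher labels so that these moves cause no shifts. Twisting a vertex causes only a shift. Dots slide through crossings up to homotopy, and tangle cobordisms act functorially.
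\item[(W3)] Adding a vertical strand labeled $N$ does not change the spaces of foams. Cups and caps labeled $N$ are invertible, and so is the vertex merging $\delta$ with a downward point. A crossing with an edge labeled $N$ is a single invertible web, which up to a shift does not depend on the sign of the crossing.
\item[(W4)] Let $W$ be an identity web, an elementary web, or a merge of several strands next to vertical strands. Then $\End(W)$ is the cohomology ring of a product of flag varieties, so the homogeneous automorphisms of $W$ are scalars. The same holds after composing $W$ with invertible complexes. Hence two homogeneous homotopy equivalences from such a complex to the same target are proportional up to homotopy.
\end{enumerate}

By (W3), webs can be put in ladder form as in \cite[Section 5]{CKM} and \cite{QR}. Given finitely many webs $W:\ba\to\bb$ of the same flux, there are an integer $m$ and invertible webs $P_\ba$ from $\ba\delta^m$ to upward sequences such that each web
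\begin{equation}
\label{eq: ladder}
P_\bb\,(W\sqcup\one_{\delta^m})\,P_\ba^{-1}
\end{equation}
is isomorphic to an upward web. Here $P_\ba$ brings one copy of $\delta$ to each downward point and merges them, so that cups and caps become splits and merges.

\subsection{Soergel bimodules}

Upward webs also define singular Soergel bimodules. For example, $\one_{\uparrow^n}$ gives $R=\C[x_1,\ldots,x_n]$. Crossings give invertible complexes of bimodules, and vertices slide and twist as in (W2). There is a 2-functor $\Phi$ from these bimodules to webs and foams, which sends polynomials to dots and preserves the crossing complexes up to shifts. See \cite{QR} and \cite[Section 2 and Appendix A]{HRWskein}. The next two lemmas are known in various forms, and we include the arguments for the versions we use.

\begin{lemma}
\label{lem: full}
The 2-functor $\Phi$ is surjective on morphisms between upward webs.
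\end{lemma}

\begin{proof}
By adjunction it suffices to treat $\Hom(\one_\ba,W)$. Conjugate $W$ by the web which splits $\ba$ into strands labeled $1$. Both for bimodules and for foams, this replaces the space by a sum of copies of itself. So we may assume that $W$ is a word in the $B_i$.

Surjectivity is unchanged by cyclic rotation of the word, and it holds for a direct sum if and only if it holds for each summand. Up to shifts we have
$$
B_iB_i\simeq B_i\oplus B_i,\qquad B_iB_{i+1}B_i\oplus B_{i+1}\simeq B_{i+1}B_iB_{i+1}\oplus B_i.
$$
By induction on the length, we may therefore apply braid relations to the word. Rotations and braid relations lead either to a word containing $B_iB_i$ or to a word with distinct letters \cite{GP}. In the first case we use induction. In the second, removing the digons of the closure one at a time shows that $\Hom(\one,W)$ is spanned by the product of the zip foams $\one\to B_i$ decorated with dots. These lie in the image.
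\end{proof}

Let $B$ be a product of the bimodules $B_i$, with left and right variables $x_i$ and $x_i'$. Its Hochschild cohomology $\HH(B)$ is the homology of $B\otimes\wedge(\theta_1,\ldots,\theta_n)$ with differential $\sum(x_i-x_i')\theta_i$. Rasmussen's differential on $\HH(B)$ is
$$
d_N=\sum_i\frac{x_i^{N+1}-(x_i')^{N+1}}{(N+1)(x_i-x_i')}\,\frac{\partial}{\partial\theta_i}.
$$
It is natural in $B$, and on $\HH(R)=\C[\xx,\theta]$ it equals $\sum x_i^N\partial/\partial\theta_i$.

\begin{lemma}
\label{lem: resolution}
The following sequence is exact:
$$
0\to\HH^n(B)\xrightarrow{d_N}\cdots\xrightarrow{d_N}\HH^0(B)=\Hom(R,B)\xrightarrow{\Phi}\Hom(\one,\Phi B)\to0.
$$
\end{lemma}

\begin{proof}
By \cite[Section 5]{Ras}, see also \cite[Section 3]{BGHW}, the homology of $d_N$ is concentrated in Hochschild degree $0$, and its dimension is the evaluation of the closed web. By (W1) and Lemma \ref{lem: full}, it remains to show that $\Phi(d_Nb)=0$ for $b\in\HH^1(B)$. For every $g:B\to R$, naturality gives $g\circ d_Nb\in(x_1^N,\ldots,x_n^N)$, so $\Phi(g)\Phi(d_Nb)=0$. Every foam $\Phi B\to\one$ has the form $\Phi(g)$, and the claim follows from (W1).
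\end{proof}

\section{Some cobordism maps}
\label{sec: cobordisms}

Fix $\alpha\ge0$. In this section all boundary sequences have flux $\alpha$, except in the proof of Proposition \ref{prop: central}.

\subsection{Sliding webs through the twist}

Let $\Tw_\ba$ be the complex of the blackboard cable of a positive kink, with strands labeled by $\ba$. It is invertible, and by (W2) we have $W\Tw_\ba\simeq\Tw_\bb W$ for every web $W:\ba\to\bb$. Let $H_\ba$ be the homology of the closure of $\Tw_\ba$. Up to a shift, this is the homology of $\Hom(\one_\ba,\Tw_\ba)$. If all labels equal $1$, it is $\KhR_N$ of a cable of the 1-framed unknot.

\begin{proposition}
\label{prop: central}
There are degree zero homotopy equivalences $c_W:W\Tw_\ba\to\Tw_\bb W$ which, up to homotopy, are compatible with composition of webs and natural with respect to all foams.
\end{proposition}

\begin{proof}
{\bf Step 1: upward webs.} We work with bimodules, where $\Tw_\ba$ is the full twist up to a shift. The complex $\sigma_i$ is quasi-isomorphic to a shift of $R$ with one action twisted by a transposition. Hence $\Tw_{\uparrow^n}$ is quasi-isomorphic to a shift of $R$.

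For general upward $\ba$ the identity bimodule is a ring $R^\ba$ of partially symmetric polynomials. Sliding the web which splits $\ba$ completely through the twist shows that $R\otimes_{R^\ba}\Tw_\ba$ is quasi-isomorphic to a shift of $R$. As $R$ is free over $R^\ba$, the Krull--Schmidt theorem implies that $\Tw_\ba$ is quasi-isomorphic to a shift of $R^\ba$.

Remove these shifts, and fix isomorphisms $\Tw_\ba\simeq R^\ba$ in the derived category of bimodules. All our bimodules are free on either side, so we obtain a map
$$
\left\{\text{chain maps }W\Tw_\ba\to\Tw_\bb W'\text{ of homological degree }0\right\}/\text{homotopy}\longrightarrow\Hom(W,W').
$$
It is bijective, because $\Tw_\bb W'\simeq W'\Tw_\ba$ and $\Tw_\ba$ is invertible. Let $c_W$ be the preimage of the identity. It is an equivalence, and injectivity gives compatibility with composition and naturality. Now apply $\Phi$. By Lemma \ref{lem: full} the resulting maps are natural for all foams between upward webs.

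{\bf Step 2: words in finitely many elementary webs.} The operation \eqref{eq: ladder} respects composition and is bijective on foams. By (W2) and (W3), it takes $\Tw_\ba$ to the twist on an upward sequence, up to a shift. Fix such an identification for each $\ba$ and transport the maps of Step 1. This gives maps $c_W$ with both properties for all words in the given webs.

{\bf Step 3: all webs.} Choose any degree zero equivalence $c_W^0$ for each elementary web, and extend to words by composition. We look for $c_W=\lambda(W)c_W^0$, where $\lambda$ is a homomorphism from the free abelian group on the elementary webs to $\C^\times$. By (W4), the maps of Step 2 have this form.

Naturality for a nonzero foam $W\to W'$ can be satisfied by Step 2, and it prescribes the value of $\lambda(W')/\lambda(W)$. By Step 2 again, any finite set of these conditions has a common solution. So together they define a homomorphism from a subgroup to $\C^\times$. It extends to the whole group because $\C^\times$ is divisible.
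\end{proof}

\subsection{Traces}

For a web $W:\ba\to\bb$ and $f\in\End(W)$, define $\tr(W,f):H_\ba\to H_\bb$ by sending $g:\one_\ba\to\Tw_\ba$ to the composition
\begin{equation}
\label{eq: trace}
\one_\bb\xrightarrow{\coev}WW^\vee\xrightarrow{f\cdot g\cdot\mathrm{id}}W\Tw_\ba W^\vee\xrightarrow{c_W}\Tw_\bb WW^\vee\xrightarrow{\ev}\Tw_\bb.
\end{equation}
It has the same degree as $f$. We abbreviate $\tr(W,\mathrm{id})$ to $\tr(W)$.

Let $G=\mathrm{GL}_N$, $\fg=\gl_N$ and $V=\C^N$. A sequence $\ba$ determines a tensor product $V_\ba$ of exterior powers of $V$ and their duals. A web determines an intertwiner, with merges acting by the wedge product. Let $\mathsf{x}\in\C[\fg]\otimes\End(V)$ be the tautological matrix.

\begin{lemma}
\label{lem: module}
There is a bigraded $G$-equivariant $\C[\fg]$-module $\cM$ such that $H_\ba=(\cM\otimes V_\ba)^G$. The map $\tr(W)$ acts by the intertwiner of $W$. A dot on a strand labeled $1$ acts on the corresponding factor by $\mathsf{x}$ or its transpose.
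\end{lemma}

\begin{proof}
By Proposition \ref{prop: central}, traces are multiplicative under composition of webs. They are also cyclic: $\tr(W,f'f)=\tr(W',ff')$ for $f:W\to W'$ and $f':W'\to W$. Hence $\tr(W)$ is additive under direct sums, and by (W1) it satisfies the web relations at $q=1$. These relations present the category of the representations $V_\ba$, by the $\mathrm{GL}_N$ form of the main theorem of \cite{CKM}. So $V_\ba\mapsto H_\ba$ extends to a linear functor $F$ on representations of central weight $\alpha$. By semisimplicity,
$$
F(E)=(\cM\otimes E)^G,\qquad \cM=\bigoplus_\lambda F(V_\lambda)\otimes V_\lambda^*.
$$

The flip of two tensor factors is, up to sign, the alternating sum of the webs in the complex of a crossing. By cyclicity, homotopic endomorphisms of a complex have the same alternating sum of traces. So dots slide through flips. They also slide along cups and caps and commute with webs on other strands.

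The dotted cap on two leftmost strands gives maps $F(V\otimes V^*\otimes E)\to F(E)$ natural in $E$, that is, an equivariant map $\fg^*\otimes\cM\to\cM$. Since dots slide through flips, the resulting operators on $\cM$ commute, and $\cM$ is a $\C[\fg]$-module. Finally, a dot on any strand is a cup followed by a dotted cap, and flips move this cap to the left. This identifies the dot with $\mathsf{x}$.
\end{proof}

\subsection{Braids and annuli}

A tangle $T$ in a normal disk of the unknot, times an interval, defines a cobordism $S^1\times T$ between cables.

\begin{lemma}
\label{lem: comparison}
a) In \eqref{eq: trace} take $f=\mathrm{id}$, replace $W$ by a crossing of two strands labeled $1$, and replace $\coev$, $c_W$ and $\ev$ by any homogeneous homotopy equivalences. The result is a nonzero multiple of the flip.

b) Suppose that all labels equal $1$, and that $T$ has a single crossing, cup or cap. Then the map induced by $S^1\times T$ is a nonzero multiple of the intertwiner of $T$.
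\end{lemma}

\begin{proof}
a) The crossing is the cone of a foam $W_0\to W_1$. By naturality, $c_{W_0}$ and $c_{W_1}$ are the diagonal entries of a triangular chain map, which slides the crossing through the twist and is a homotopy equivalence. The adjunction maps of the crossing complex are equivalences too, since it is invertible. By (W4) we may use these choices. The off-diagonal entry is killed by $\ev$, so we get $\pm(\tr(W_1)-\tr(W_0))$. This is the flip up to sign.

b) The cobordism creates $T^\vee T$, carries $T$ once around the knot, and cancels $TT^\vee$. Hence it induces \eqref{eq: trace}, with $c_W$ replaced by the map of an isotopy. For a cup or a cap apply (W4), and for a crossing apply (a).
\end{proof}

\section{Skein lasagna module}
\label{sec: lasagna}

Let $O_{\pm1}(k_+,k_-)$ be the cable of the $(\pm1)$-framed unknot with $k_+$ positive and $k_-$ negative strands. Let $\psi^{[d]}$ be the map of the annulus with $d$ dots which adds one strand of each orientation. We use the following as the definition of our modules, together with the fact that a 4-handle does not change them \cite{MN}.

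\begin{theorem}\cite[Theorem 1.1]{MN}
\label{thm: MN}
The modules $S_N(\CP;\alpha)$ and $S_N(\CPb;\alpha)$ are isomorphic to
$$
\bigoplus_{k_+-k_-=\alpha}q^{(1-N)(k_++k_-)}\KhR_N\left(O_{\pm1}(k_+,k_-)\right)/\sim
$$
for the signs $+$ and $-$ respectively. The relations are
\begin{equation}
\label{eq: relations}
\beta_*v\sim v,\qquad \psi^{[d]}v\sim0\quad(d<N-1),\qquad\psi^{[N-1]}v\sim v,
\end{equation}
where $\beta$ runs over the braids which preserve the orientations of the strands.
\end{theorem}

Complex conjugation identifies the summands for $\alpha$ and $-\alpha$, so we continue to assume $\alpha\ge0$.

\begin{definition}
For $n=\alpha+mN$ with $m\ge0$, let
$$
I_n=\left(\cM\otimes\Sym^nV\otimes{\det}^{-m}\right)^G\subset H_{\uparrow^n(\delta^*)^m}.
$$
Let $\kappa:I_{n+N}\to I_n$ be the contraction of the last $N$ factors with
$$
v_1\otimes\cdots\otimes v_N\mapsto v_1\wedge\mathsf{x}v_2\wedge\cdots\wedge\mathsf{x}^{N-1}v_N.
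$$
Let $\kappa':I_n\to I_{n+N}$ be the multiplication by the function $\det(w,w\mathsf{x},\ldots,w\mathsf{x}^{N-1})$ of $w\in V^*$.
\end{definition}

Each of these maps uses $\binom N2$ dots. So both preserve $h$ and raise $q$ by $N(N-1)$.

\begin{proposition}
\label{prop: colimit}
We have
$$
S_N(\CP;\alpha)\simeq\varinjlim\left(q^{(1-N)n}I_n,\kappa'\right),\qquad
S_N(\CPb;-\alpha)\simeq\varinjlim\left(q^{(1-N)n}I_n^*,\kappa^*\right).
$$
\end{proposition}

\begin{proof}
The homology of the mirror of a link, with its orientation reversed, is dual to the homology of the link, compatibly with cobordisms \cite{MWW,MN}. Hence the descriptions of cobordism maps and dots in Lemmas \ref{lem: module} and \ref{lem: comparison}(b) also hold for the $(-1)$-framed unknot and flux $-\alpha$, with $\cM$ replaced by the restricted dual $\cM^*=\bigoplus F(V_\lambda)^*\otimes V_\lambda$.

We first remove the scalars, for either framing. A braid $\beta$ as in \eqref{eq: relations} acts by its permutation of the tensor factors times a character $\chi(\beta)$. We claim that $\chi$ is trivial. Consider the deformation of $\KhR_N$ in which $x^N$ is replaced by a polynomial with distinct roots. By the decomposition theorem of \cite{MWW2}, its skein lasagna module is nonzero in every homology class. By general position, a nonzero element comes from the deformed homology of the cable for all large $k_\pm$. So that homology has a nonzero braid-invariant functional.

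The associated graded of the deformed homology is a subquotient of $\KhR_N$, compatibly with cobordisms. Thus $\KhR_N$ of the cable has a trivial subquotient, and $\chi^{-1}$ occurs in the representation $V^{\otimes k_+}\otimes(V^*)^{\otimes k_-}$ of $S_{k_+}\times S_{k_-}$. For $k_\pm>N$ no sign representation occurs there, so $\chi=1$. The same follows for all $k_\pm$, because $\psi^{[0]}$ is injective by Lemma \ref{lem: comparison}(b) and intertwines the braid actions.

The braid relations therefore replace tensor powers by symmetric powers, which we view as functions of $(v,w)\in V\times V^*$. The map $\psi^{[d]}$ becomes the multiplication by $w(\mathsf{x}^dv)$, times a nonzero scalar depending only on $k_+$. We remove these scalars by rescaling the summands. Taking $G$-invariants is exact, so the two lasagna modules are
$$
\left(\cM\otimes_{\C[\fg]}\C[Z]\right)^G\quad\text{and}\quad\left(\cM^*\otimes_{\C[\fg]}\C[Z]\right)^G.
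$$
Here $Z\subset\fg\times V\times V^*$ is the scheme defined by $w(\mathsf{x}^dv)=0$ for $d<N-1$ and $w(\mathsf{x}^{N-1}v)=1$.

On $Z$ the matrix $\left(w(\mathsf{x}^{a+b}v)\right)_{0\le a,b<N}$ has ones on the antidiagonal and zeros above it. Hence $D=\det(v,\mathsf{x}v,\ldots,\mathsf{x}^{N-1}v)$ is invertible. Conversely, if $D$ is invertible then the equations determine $w$ uniquely. This holds for points over any ring, so
$$
\C[Z]=\C[\fg\times V][D^{-1}]=\varinjlim_m\ \C[\fg]\otimes\Sym V^*\otimes{\det}^{m},
$$
where the maps are the multiplication by $D$. The central weight forces the degree in $\Sym V^*$ to be $n=\alpha+mN$, and the multiplication by $D$ is dual to $\kappa$. This proves the second formula. The first follows by exchanging $v$ and $w$.
\end{proof}

\section{The Fock space}
\label{sec: Fock}

\subsection{The stable range}

We regard $A_n$ as the space of alternating elements of $U^{\otimes n}=\C[\xx,\yy]/(x_1^N,\ldots,x_n^N)$. An element $f\in\fa$ acts by the multiplication by $p_f=\sum_if(x_i,y_i)$.

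Let $j_n$ be the least $y$-degree in $A_n$. The \emph{energy} of a homogeneous $v\in A_n$ is $\deg_yv-j_n$. The map $\kappa_0$ preserves it. The \emph{depth} of an element
$$
v\otimes(yf_1\wedge\cdots\wedge yf_k)\in A_n\otimes\wedge^k\fa
$$
is twice the energy of $v$ plus $\sum_l(2\deg_yf_l+1)$. The Koszul differential raises the depth by one. We say that a statement holds \emph{stably} if for every $d$ it holds in depth at most $d$ once $n$ is large enough.

\begin{lemma}
\label{lem: sea}
A wedge of monomials in $A_n$ of energy at most $d$ contains every $x^ay^b$ with $b<\lfloor n/N\rfloor-d$. Consequently, $\kappa_0\otimes1:A_{n+N}\otimes\wedge\fa\to A_n\otimes\wedge\fa$ is stably bijective.
\end{lemma}

\begin{proof}
Suppose that the wedge misses $x^ay^b$ with $b<\lfloor n/N\rfloor$. Then it contains a monomial of $y$-degree at least $\lfloor n/N\rfloor$. Replacing that monomial by $x^ay^b$ lowers the energy by at least $\lfloor n/N\rfloor-b$, so this number is at most $d$. The second statement follows from \eqref{eq: kappa0}.
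\end{proof}

Let $\eta_1,\ldots,\eta_n$ be odd variables permuted by $S_n$. For a $U^{\otimes n}$-module $M$ define
\begin{equation}
\label{eq: phi}
\varphi:M\otimes\wedge\fa\to M\otimes\wedge(\eta),\qquad
v\otimes(yf_1\wedge\cdots\wedge yf_k)\mapsto v\prod_{l=1}^k\left(\sum_if_l(x_i,y_i)\eta_i\right).
\end{equation}

\begin{lemma}
\label{lem: phi}
a) Suppose that $M$ is $S_n$-equivariant and generated by its sign component $M^{\sgn}$. Then $\varphi$ maps $M^{\sgn}\otimes\wedge\fa$ onto $(M\otimes\wedge(\eta))^{\sgn}$.

b) For $M=U^{\otimes n}$, the restriction of $\varphi$ to $A_n\otimes\wedge\fa$ is stably injective.
\end{lemma}

\begin{proof}
a) By averaging, the target is the product of $M^{\sgn}$ with the algebra $(U^{\otimes n}\otimes\wedge(\eta))^{S_n}$. In characteristic zero this algebra is generated by the power sums $\sum f(x_i,y_i)$ and $\sum f(x_i,y_i)\eta_i$. Those of the first kind preserve $M^{\sgn}$.

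b) In depth at most $d$, the number $k$, the energy of $v$ and all $\deg_yf_l$ are at most $d$. Consider the coefficient of $\eta_1\cdots\eta_k$ in \eqref{eq: phi}. It suffices to show that, within these bounds, the multiplication in the first $k$ factors
$$
A_n\otimes U^{\otimes k}\to U^{\otimes n}
$$
is injective. Assume $\lfloor n/N\rfloor\ge d+d(d+1)$, and put $u_l=x^{N-1}y^{l(d+1)-1}$.

Let $v$ be a wedge of monomials and let $f_1,\ldots,f_k$ be monomials. Then $u_l/f_l$ is a monomial whose $y$-degree lies in the interval $[(l-1)(d+1),l(d+1)-1]$. These intervals are disjoint. By Lemma \ref{lem: sea}, $v$ contains every monomial with $y$-degree in any of them.

Therefore the coefficient of $u_1\otimes\cdots\otimes u_k$ in $(f_1\otimes\cdots\otimes f_k)v$ is, up to sign, the wedge $v$ with the monomials $u_l/f_l$ deleted. It misses exactly one monomial in each of the $k$ intervals, so it determines all $f_l$, and then $v$. Distinct basis vectors thus give distinct basis vectors.
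\end{proof}

\subsection{Level one modules}

\begin{lemma}
\label{lem: affine}
The graded dual of $H_*(\fa;\cF_\alpha)$ is $H^*(t\,\fz[t];L(\Lambda_\alpha))$.
\end{lemma}

\begin{proof}
Multiply each factor of a wedge in $A_{\alpha+mN}$ by $y^{-m}$, and append all monomials of $y$-degree less than $-m$. This identifies $\cF_\alpha$ with the charge $\alpha$ part of the semi-infinite wedge space of $\C^N[y,y^{-1}]$. Here $x$ is a principal nilpotent matrix, and we put $y=t^{-1}$.

This space is the tensor product of $L(\Lambda_\alpha)$ with the free module of rank one over the operators $p_{y^b}$, $b\ge1$; see \cite[Lecture 9]{KR}. The matrices $x,\ldots,x^{N-1}$ span $\fz$, so $\fa=y\C[y]\oplus y\fz[y]$. Hence
$$
H_*(\fa;\cF_\alpha)=H_*\left(t^{-1}\fz[t^{-1}];L(\Lambda_\alpha)\right).
$$
Now dualize using the contravariant form. It replaces $t^{-1}$ by $t$, and $x$ by its transpose, which is again a principal nilpotent.
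\end{proof}

\section{Homology of $(n,n)$ torus links}
\label{sec: Tnn}

In this section we ignore overall $q$-shifts. As in \cite{GH}, we place positive crossings in homological degrees $0,1$ and negative crossings in degrees $-1,0$. Let $\FT_n$ be the full twist on $\uparrow^n$. For $\ba={\uparrow^n(\delta^*)^m}$, (W3) gives $\Tw_\ba\simeq\FT_n\sqcup\one$ up to a shift. So we may regard $I_n$ as a subspace of the homology of $\Hom(\one,\FT_n)$, which is $\KhR_N(T(n,n))$.

\subsection{The $y$-ified homology}

We recall some constructions from \cite{GH}, see also \cite[Section 2]{BGHW}. Let $y_1,\ldots,y_n$ be variables of bidegree $(h,q)=(2,-2)$. The complex of bimodules of a braid has a deformation over $\C[\yy]$, called its $y$-ification. For a pure braid the deformed differential squares to $\sum(x_i-x_i')y_i$. These curved complexes satisfy the braid relations up to homotopy. By the perturbation lemma, a $y$-ification can be transferred along any homotopy equivalence of the underlying complexes.

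There is a degree zero crossing change map $\sigma_i\to\sigma_i^{-1}$. It becomes an equivalence after inverting $y_i-y_{i+1}$, and at $\yy=0$ its cone is the Koszul complex of $x_i-x_{i+1}$. A sequence of $\binom n2$ crossing changes gives the \emph{splitting map} $\Psi_n:\FT_n\to\one$. It sends the class of the oriented resolution to $\pm\prod_{i<j}(y_i-y_j)$.

Let $\cJ_n\subset\C[\xx,\yy,\theta]$ be the ideal generated by the alternating elements. Let $\cJ_n^l$ be its part of degree $l$ in $\theta$.

\begin{theorem}\cite{GH}
\label{thm: GH}
The splitting map identifies the homology of the $y$-ified complex $\HH(\FT_n)[\yy]$ with $\cJ_n$.
\end{theorem}

Any two splitting maps are proportional on $\cJ_n^0$, since this ideal has no common factor.

\begin{lemma}
\label{lem: Hilbert}
The homology of $\cJ_n$ with respect to $d_N=\sum x_i^N\partial/\partial\theta_i$ is concentrated in $\theta$-degree zero.
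\end{lemma}

\begin{proof}
Let $\cT$ be the tautological bundle on $\mathrm{Hilb}^n(\C^2)$, and let $\mathcal X_n$ be the isospectral Hilbert scheme. It is reduced, irreducible, and flat over $\mathrm{Hilb}^n(\C^2)$ \cite{Haiman0}. Every $f\in\C[x,y]$ defines a section of $\cT$. By \cite[Theorem 2.1]{Haiman}, the bundle $\cT^{\otimes l}$ has no higher cohomology on $\mathcal X_n$, and its sections are generated over $\C[\xx,\yy]$ by the products $f_1\otimes\cdots\otimes f_l$. The same then holds for $\wedge^l\cT$.

Over the locus of distinct points, evaluation trivializes $\cT$. Identify its $i$-th basis vector with $\partial/\partial\theta_i$, so that the section $f$ becomes $\partial_f=\sum f(x_i,y_i)\partial/\partial\theta_i$. Then $\bigoplus_lH^0(\mathcal X_n,\wedge^l\cT)$ is identified with the $\C[\xx,\yy]$-span of the elements
$$
\partial_{f_1}\cdots\partial_{f_l}(\theta_1\cdots\theta_n).
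$$
These elements are alternating. Their span contains all alternating elements, because invariants are generated by power sums. It is an ideal, because the anticommutator of $\theta_i$ with $\partial_f$ is $f(x_i,y_i)$. Hence the span is $\cJ_n$, and $(\cJ_n,d_N)$ is the complex of global sections of the Koszul complex
$$
\mathcal O\to\cT\to\cdots\to\wedge^n\cT
$$
of the section $x^N$.

A zero of this section is a subscheme supported on the line $x=0$. If the support has $r$ points, then it depends on $r$ parameters, and the subschemes with a given support form a variety of dimension $n-r$ \cite{Br}. So the zero locus has codimension at least $n$ in the smooth variety $\mathrm{Hilb}^n(\C^2)$. The Koszul complex is therefore exact except at its last term. It stays so on $\mathcal X_n$ by flatness, and on global sections because its terms have no higher cohomology.
\end{proof}

Let $C_n=\Hom(\one,\Phi\FT_n)[\yy]$ be the $y$-ified $\gl_N$ complex of $T(n,n)$, and let $M_n$ be its homology. The curvature vanishes on $C_n$, so it is a complex of $U^{\otimes n}$-modules. The splitting map gives a $U^{\otimes n}$-linear chain map $\Psi_n:C_n\to U^{\otimes n}$.

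\begin{proposition}
\label{prop: Mn}
The functor $\Phi$ identifies $M_n$ with $\cJ_n^0/d_N\cJ_n^1$. For the resulting action of $S_n$, the module $M_n$ is generated by $M_n^{\sgn}$, and $\Psi_n$ restricts to an isomorphism $M_n^{\sgn}\simeq A_n$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: resolution}, $C_n$ is quasi-isomorphic to the total complex of $\HH(\FT_n)[\yy]$ with the additional differential $d_N$. Filter it by Hochschild degree. By Theorem \ref{thm: GH} and naturality of $d_N$, the first page is $(\cJ_n,d_N)$. The spectral sequence collapses by Lemma \ref{lem: Hilbert}, which proves the first statement.

The ideal $\cJ_n^0$ is generated by alternating polynomials. Moreover, $\cJ_n^{\sgn}=\C[\xx,\yy,\theta]^{\sgn}$, and its homology with respect to $d_N$ is $(U^{\otimes n})^{\sgn}=A_n$.
\end{proof}

\subsection{Braid group action}

Consider the two Koszul complexes
$$
K_n=C_n\otimes\wedge(\eta),\qquad K_n'=C_n\otimes\wedge\fa.
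$$
In the first, $\eta_i$ is sent to $y_i$. In the second, the generator $\varepsilon_f$ corresponding to a monomial $f\in\fa$ is sent to $p_f$. The formula \eqref{eq: phi} defines a chain map $\varphi:K_n'\to K_n$. Since $C_n$ is free over $\C[\yy]$, the homology of $K_n$ is $\KhR_N(T(n,n))$.

We define the depth in these complexes as the homological degree minus $2j_n$, in agreement with Section \ref{sec: Fock}. Both are finite-dimensional in each depth. We filter them by exterior degree, so the first pages of the spectral sequences are $M_n\otimes\wedge(\eta)$ and $M_n\otimes\wedge\fa$.

\begin{lemma}
\label{lem: action}
Each simple transposition $s_i$ lifts to filtered chain endomorphisms of $K_n$ and $K_n'$, which act on the first pages by $s_i\otimes s_i$ and $s_i\otimes1$. On the homology of $K_n$, the lift is a nonzero multiple of the flip of the strands $i$ and $i+1$.
\end{lemma}

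\begin{proof}
Choose equivalences $u:\one\to\sigma_i\sigma_i^{-1}$ and $u':\sigma_i\FT_n\sigma_i^{-1}\to\FT_n$ of $y$-ified complexes of bimodules. Given $g:\one\to\FT_n$, exchange $y_i$ with $y_{i+1}$ and form
\begin{equation}
\label{eq: conjugation}
u'\circ(\sigma_i\,g\,\sigma_i^{-1})\circ u.
\end{equation}
This operation is defined both for bimodules and for foams, and it commutes with $\Phi$. On $\cJ_n^0$ it is a degree zero bijection which is $s_i$-semilinear over $\C[\xx,\yy]$, because dots slide through crossings. The degree zero automorphisms of an ideal are scalars. So after rescaling $u'$ the operation acts on $\cJ_n^0$, and hence on $M_n$, by $s_i$.

The operation is strictly semilinear over $\C[\yy]$. It therefore extends to $K_n$ by exchanging $\eta_i$ with $\eta_{i+1}$. The last statement is then Lemma \ref{lem: comparison}(a).

For $K_n'$ we factor \eqref{eq: conjugation} through the complex $C'=\Hom(\sigma_i\sigma_i^{-1},\sigma_i\FT_n\sigma_i^{-1})[\yy]$ of foams. Let $x_l$ and $x_l'$ be the dots on the outer and inner ends of $\sigma_i$ in the source. The map $C_n\to C'$ intertwines $p_f$ with $p_f'=\sum_lf(x'_{s_i(l)},y_l)$, and the map $C'\to C_n$ commutes with $p_f$.

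On $\sigma_i$ we have $x_l=x_l'$ for $l\ne i,i+1$, and $x_i+x_{i+1}=x_i'+x_{i+1}'$. Hence
$$
p_f-p_f'=(x_i-x_{i+1}')\,b_f
$$
for some polynomials $b_f$. The dot sliding homotopy $\xi$ on $\sigma_i$ commutes with all the variables and squares to zero. Its anticommutator with the $y$-ified differential is $x_i-x_{i+1}'$. Put $\iota=\sum_fb_f\,\partial/\partial\varepsilon_f$. Since $\xi^2=\iota^2=0$, the operators $1\pm\xi\iota$ are mutually inverse isomorphisms between the Koszul complexes $C'\otimes\wedge\fa$ for $p_f$ and for $p_f'$. They act by the identity on the associated graded. Inserting the appropriate one between the two maps gives the required lift.
\end{proof}

\subsection{The symmetric part}

Choose a word in the $s_i$ for each $w\in S_n$. Using Lemma \ref{lem: action}, lift the antisymmetrizer $\frac1{n!}\sum\sgn(w)w$ to endomorphisms of $K_n$ and $K_n'$. The lifts need not be idempotent. Their generalized eigenspaces for the eigenvalue $1$ are nevertheless direct summands as filtered complexes, and we denote them by $K_n^{\sgn}$ and $K_n'^{\,\sgn}$. The first pages of these summands are
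$$
(M_n\otimes\wedge(\eta))^{\sgn}\quad\text{and}\quad M_n^{\sgn}\otimes\wedge\fa=A_n\otimes\wedge\fa.
$$
The filtrations are finite in each depth. So a filtered map which is stably bijective on the first page is stably bijective on homology.

\begin{proposition}
\label{prop: symmetric part}
a) The map $\varphi:A_n\otimes\wedge\fa\to(M_n\otimes\wedge(\eta))^{\sgn}$ is stably bijective.

b) The homology of $K_n^{\sgn}$ is stably isomorphic to $H_*(\fa;A_n)$.

c) For large $n$, the homology of $K_n^{\sgn}$ is the subspace $I_n$.
\end{proposition}

\begin{proof}
a) The map is surjective by Proposition \ref{prop: Mn} and Lemma \ref{lem: phi}(a). Its composition with $\Psi_n$ is stably injective by Lemma \ref{lem: phi}(b).

b) Consider the filtered chain maps
$$
K_n^{\sgn}\longleftarrow K_n'^{\,\sgn}\longrightarrow A_n\otimes\wedge\fa.
$$
The left one is $\varphi$ followed by the projection to the summand. The right one is $\Psi_n$ followed by the antisymmetrizer $U^{\otimes n}\to A_n$, and both of these commute with $\fa$. On the first page the left map is stably bijective by (a), and the right map is bijective by Proposition \ref{prop: Mn}.

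c) On the homology of $K_n$ the lift of $s_i$ equals $\lambda_i$ times the flip. The flips satisfy the relations of $S_n$, and so do the lifts on the associated graded of the homology. Hence all $\lambda_i$ are equal to the same sign. The homology of $K_n^{\sgn}$ is therefore either the symmetric or the antisymmetric part with respect to the flips. For large $n$ it is nonzero in depth $0$ by (b). The antisymmetric part is zero for $n>N$, since $\wedge^nV=0$.
\end{proof}

\subsection{Removing $N$ strands}

It remains to identify $\kappa$. Let $W:{\uparrow^{n+N}}\to{\uparrow^n\delta}$ be the web merging the last $N$ strands. We have
$$
\End(W)=\C[x_1,\ldots,x_n]/(x_1^N,\ldots,x_n^N)\otimes H^*(\Fl_N),
$$
where the cohomology of the full flag variety is generated by the dots $x_{n+1},\ldots,x_{n+N}$. Closing an endomorphism of $W$ with $\coev$ and $\ev$ integrates it over $\Fl_N$, up to sign. By (W3) and (W4), $\kappa$ is a nonzero multiple of the map \eqref{eq: trace} for this web, with
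$$
f=x_{n+2}x_{n+3}^2\cdots x_{n+N}^{N-1}
$$
and any homogeneous equivalence $c:W\FT_{n+N}\to(\FT_n\sqcup\one_\delta)W$.

Write $\FT_{n+N}=(\FT_n\sqcup\FT_N)Y$, where $Y$ is the pure braid in which the last $N$ strands go once around the first $n$. Twisting vertices gives $W(\one\sqcup\FT_N)\simeq W$. Next, slide the merge through $Y$. This produces $2n$ positive crossings with labels $1$ and $N$. Each is a two-term complex in degrees $0,1$, whose term of degree $0$ has an edge labeled $N+1$ and so vanishes for $\gl_N$. Thus $WY$ is equivalent to $W$ placed in homological degree $2n$.

Now set $y_{n+1}=\cdots=y_{n+N}=0$. By the perturbation lemma both equivalences lift to the $y$-ifications. The transferred differential on $W$ vanishes, since $W$ lies in a single homological degree. We obtain a $y$-ified equivalence $c$, and \eqref{eq: trace} defines a chain map
$$
\widetilde\kappa:C_{n+N}\to C_n
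$$
which reduces to $\kappa$ at $\yy=0$, up to a nonzero scalar. It commutes with $x_i$ and $y_i$ for $i\le n$, and it kills the multiples of the other $y_i$.

\begin{proposition}
\label{prop: kappa}
For all $n\ge0$ we have $\Psi_n\widetilde\kappa\doteq\kappa_0\Psi_{n+N}$ on $M_{n+N}^{\sgn}$.
\end{proposition}

\begin{proof}
We may take $\Psi_{n+N}$ to be the product of $\Psi_n$, $\Psi_N$ and a splitting map $Y\to\one$. Under the two equivalences above, the last two factors become homogeneous elements $r$ and $r'$ of
$$
\End(W)[y_1,\ldots,y_n]=U^{\otimes n}\otimes H^*(\Fl_N).
$$
Each of the $\binom N2$ crossing changes in $\Psi_N$ acts on the merge by a linear form in the dots. So $r$ lies in the top degree of $H^*(\Fl_N)$. The element $r'$ has $y$-degree $n$, and it becomes invertible after inverting $y_1,\ldots,y_n$. The dots are nilpotent and $r'$ is homogeneous, so $r'$ is a nonzero multiple of a monomial in $y_1,\ldots,y_n$.

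Let $g$ be a cycle representing a class in $M_{n+N}^{\sgn}$, and put $v=\Psi_{n+N}(g)\in A_{n+N}$. Consider the composition
$$
\overline g:\ W\xrightarrow{g}W\FT_{n+N}\xrightarrow{c}(\FT_n\sqcup\one_\delta)W\xrightarrow{\Psi_n}W,
$$
and let $\overline g_0\in U^{\otimes n}$ be its component in $H^0(\Fl_N)$. The class $f$ spans the top degree of $H^*(\Fl_N)$, so
$$
\Psi_n\widetilde\kappa(g)=\pm\int_{\Fl_N}f\,\overline g\doteq\overline g_0.
$$

On the other hand, the image of $v$ in $U^{\otimes n}\otimes H^*(\Fl_N)$ is $rr'\overline g=r'\overline g_0\otimes r$. We can also compute this image directly. After setting the last $N$ variables $y_i$ to zero, only the wedges containing all of $1,x,\ldots,x^{N-1}$ survive. We get
$$
r'\,\overline g_0\otimes r\doteq y_1\cdots y_n\,\kappa_0(v)\otimes\Delta,
$$
where $\Delta\ne0$ is the class of the Vandermonde determinant in $H^*(\Fl_N)$.

Choose $v$ with $\kappa_0(v)=\prod_{i<j}(y_i-y_j)$. It follows that $r\doteq\Delta$ and that the monomial $r'$ divides $y_1\cdots y_n$. As $r'$ has degree $n$, we get $r'\doteq y_1\cdots y_n$. Hence $\overline g_0\doteq\kappa_0(v)$ for all $v$, with a scalar independent of $v$.
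\end{proof}

\begin{theorem}
\label{thm: stable}
The map $\kappa:I_{n+N}\to I_n$ preserves the depth and is stably bijective. The space $I_n$ is stably isomorphic to $H_*(\fa;\cF_\alpha)$.
\end{theorem}

\begin{proof}
Extend $\widetilde\kappa$ to a filtered chain map $K_{n+N}\to K_n$ by sending $\eta_i$ to zero for $i>n$. On homology it induces $\kappa$, up to a nonzero scalar. By \eqref{eq: phi}, the map $\varphi$ intertwines it with $\widetilde\kappa\otimes1:K_{n+N}'\to K_n'$.

Consider its component $K_{n+N}^{\sgn}\to K_n^{\sgn}$. By Propositions \ref{prop: symmetric part}(a) and \ref{prop: kappa}, on the first page it is stably a nonzero multiple of $\kappa_0\otimes1$. This map preserves the depth and is stably bijective by Lemma \ref{lem: sea}. Both statements now follow from Proposition \ref{prop: symmetric part}(b,c) and Lemma \ref{lem: sea}.
\end{proof}

\section{$(-1)$-framed unknot}
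\label{sec: negative}

We return to the grading conventions of Section \ref{sec: background}.

\begin{proof}[Proof of Theorem \ref{thm: negative intro}]
The maps $\kappa$ between the spaces $q^{(N-1)n}I_n$ preserve both gradings. They also preserve the depth, so the depth differs from $h$ by a constant independent of $n$. By Theorem \ref{thm: stable}, this inverse system stabilizes in each homological degree, with limit $H_*(\fa;\cF_\alpha)$. By Proposition \ref{prop: colimit}, the graded dual of the limit is $S_N(\CPb;-\alpha)$. The description through $\widehat{\fsl}_N$ follows from Lemma \ref{lem: affine}.

It remains to find the gradings. Shift each $C_n$ so that its reduction at $\yy=0$ computes $q^{(N-1)n}H_{\uparrow^n(\delta^*)^m}$. Then $\widetilde\kappa$ has degree zero, and by Proposition \ref{prop: kappa} so does $\kappa_0$. It therefore suffices to find the gradings for $n=\alpha$.

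The element $\prod_{i<j}(y_i-y_j)\in A_\alpha$ has weight $\left(0,\binom\alpha2\right)$ and corresponds to the unit of the oriented resolution. It has $h=0$. The $\alpha$ circles and the $\alpha$ kinks each contribute $1-N$ to its quantum grading, and the normalization contributes $\alpha(N-1)$. So it has $q=\alpha(1-N)$. The variables $x$ and $y$ have bidegrees $(0,2)$ and $(2,-2)$, and each exterior factor lowers $h$ by one. Hence a class of weight $(i,j)$ in $H_k$ has
$$
h=2j-k-\alpha(\alpha-1),\qquad q=\alpha(\alpha-N)+2i-2j.
$$
Passing to the dual gives \eqref{eq: gradings}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: size}]
a) The complex $\cF_\alpha\otimes\wedge\fa$ is finite-dimensional in each depth and vanishes in negative depth. Write $\alpha=lN+r$. The part of depth zero is spanned by the wedges in $A_\alpha$ which contain all monomials of $y$-degree less than $l$ and $r$ monomials of $y$-degree $l$. There are $\binom Nr$ of them, and they survive in homology. They have $k=0$ and $j=N\binom l2+rl$, and \eqref{eq: gradings} gives the stated degree.

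b) Sorting the monomials by their power of $x$ writes the Fock space as a tensor product of $N$ Fock spaces of one fermion. By the Jacobi triple product identity, the charge $m_a$ part of the $a$-th factor has character
$$
u^{am_a}v^{\binom{m_a}2}\prod_{b\ge1}(1-v^b)^{-1}.
$$
The exterior algebra $\wedge\fa$ contributes $\prod_{a=0}^{N-1}\prod_{b\ge1}(1-u^av^b)$, and the formula follows. At $u=1$ it becomes a theta series with infinitely many nonzero coefficients, so the homology is infinite-dimensional.
\end{proof}

\section{1-framed unknot}
\label{sec: positive}

\begin{proof}[Proof of Theorem \ref{thm: positive intro}]
Fix $\alpha\ge0$ and a homological degree $h$. The corresponding part $I_n^h$ of $I_n$ is finite-dimensional. By Theorem \ref{thm: stable}, the map $\kappa:I_{n+N}^h\to I_n^h$ is bijective for large $n$. It raises $q$ by $N(N-1)>0$. Hence the quantum degrees occurring in the spaces $I_n^h$ are bounded above, uniformly in $n$.

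The map $\kappa':I_n^h\to I_{n+N}^h$ also raises $q$ by $N(N-1)$. Every class is therefore killed by an iterate of $\kappa'$, and the colimit in Proposition \ref{prop: colimit} is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: spheres}]
Blow up all double points of $\Sigma$. A positive double point lowers the self-intersection by $4$, and a negative one does not change it. So we obtain an embedded sphere of positive self-intersection. After further blow-ups at its points, the self-intersection equals $1$. Hence
$$
X\,\sharp\,k\CPb\simeq X'\,\sharp\,\CP
$$
for some $k\ge0$ and some $X'$. The connected sum formula \cite[Theorem 1.4]{MN} and Theorem \ref{thm: positive intro} give
$$
S_N(X,L)\otimes S_N(\CPb)^{\otimes k}\simeq S_N(X',L)\otimes S_N(\CP)=0.
$$
By Corollary \ref{cor: size} we have $S_N(\CPb)\ne0$, so $S_N(X,L)=0$. For $S^2\times S^2$, take the diagonal sphere.
\end{proof}

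\begin{thebibliography}{99}

\bibitem{AGL} A. Alishahi, E. Gorsky and B. Liu, \emph{Floer lasagna modules for some 2-handlebodies}, arXiv:2610.34744.

\bibitem{BGHW} W. Ballinger, E. Gorsky, M. Hogancamp and J. Wang, \emph{Stable deformed $\gl_N$ homology of torus knots}, arXiv:2507.00175.

\bibitem{Br} J. Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\C\{x,y\}$}, Invent. Math. 41 (1977).

\bibitem{CKM} S. Cautis, J. Kamnitzer and S. Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).

\bibitem{Chen} D. Chen, \emph{Floer lasagna modules from link Floer homology}, arXiv:2203.07650.

\bibitem{ETW} M. Ehrig, D. Tubbenhauer and P. Wedrich, \emph{Functoriality of colored link homologies}, Proc. Lond. Math. Soc. 117 (2018).

\bibitem{GP} M. Geck and G. Pfeiffer, \emph{On the irreducible characters of Hecke algebras}, Adv. Math. 102 (1993).

\bibitem{GH} E. Gorsky and M. Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022).

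\bibitem{GHW} E. Gorsky, M. Hogancamp and P. Wedrich, \emph{Derived traces of Soergel categories}, Int. Math. Res. Not. (2022).

\bibitem{GNR} E. Gorsky, A. Negu\c{t} and J. Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology}, Adv. Math. 378 (2021).

\bibitem{GW} E. Gorsky and P. Wedrich, \emph{Evaluations of annular Khovanov--Rozansky homology}, Math. Z. 303 (2023).

\bibitem{GLW} J. E. Grigsby, A. Licata and S. Wehrli, \emph{Annular Khovanov homology and knotted Schur--Weyl representations}, Compos. Math. 154 (2018).

\bibitem{Haiman0} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem{Haiman} M. Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. 149 (2002).

\bibitem{HRWskein} M. Hogancamp, D. E. V. Rose and P. Wedrich, \emph{A skein relation for singular Soergel bimodules}, arXiv:2107.08117.

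\bibitem{HRW} M. Hogancamp, D. E. V. Rose and P. Wedrich, \emph{A Kirby color for Khovanov homology}, arXiv:2210.05640.

\bibitem{KR} V. Kac and A. Raina, \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}, World Scientific, 1987.

\bibitem{MN} C. Manolescu and I. Neithalath, \emph{Skein lasagna modules for 2-handlebodies}, J. Reine Angew. Math. 788 (2022).

\bibitem{McC} C. McCulloch, \emph{Computations of Floer lasagna modules for traces of negative L-space knots}, arXiv:2609.17503.

\bibitem{MWW} S. Morrison, K. Walker and P. Wedrich, \emph{Invariants of 4-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).

\bibitem{MWW2} K. Morrison, K. Walker and P. Wedrich, \emph{Invariants of surfaces in smooth 4-manifolds from link homology}, arXiv:2401.06600.

\bibitem{QR} H. Queffelec and D. E. V. Rose, \emph{The $\fsl_n$ foam 2-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality}, Adv. Math. 302 (2016).

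\bibitem{Ras} J. Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. 19 (2015).

\bibitem{RW} Q. Ren and M. Willis, \emph{Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.

\bibitem{RvM} K. Ritter von Merkl, \emph{Computing colored Khovanov homology}, arXiv:2505.03916.

\bibitem{RoW} L.-H. Robert and E. Wagner, \emph{A closed formula for the evaluation of foams}, Quantum Topol. 11 (2020).

\bibitem{SZ} I. Sullivan and M. Zhang, \emph{Kirby belts, categorified projectors, and the skein lasagna module of $S^2\times S^2$}, arXiv:2402.01081.

\bibitem{VW} C. Vafa and E. Witten, \emph{A strong coupling test of $S$-duality}, Nuclear Phys. B 431 (1994).

\end{thebibliography}

\end{document}
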